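\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\title{On $p$-adic actions on cohomology manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
For a prime $p$ and a ring $R$, the Hilbert--Smith problem over $R$ asks whether the group $\Z_p$ of $p$-adic integers can act effectively on a connected cohomology manifold over $R$. We show that $\Z_p$ acts freely on a compact, finite-dimensional cohomology $10$-manifold over $\Z[1/6]$. In particular, for $p\ge5$ the Hilbert--Smith conjecture is false for mod~$p$ cohomology manifolds, in every dimension $n\ge10$.
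\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$. The Hilbert--Smith conjecture, in its usual reduced form, says that $\Z_p$ cannot act effectively on a connected manifold. Pardon \cite{Pa} proved it in dimension three, and a proof for topological manifolds of all dimensions is given in the recent preprint \cite{OA}. The classical approach was through Smith theory, whose natural objects are the mod~$p$ cohomology manifolds of \cite{Bo}. Yang \cite{Ya} and Bredon, Raymond and Williams \cite{BRW} showed that the orbit space of a $p$-adic action on a cohomology manifold must have larger cohomological dimension than the space itself, but reached no contradiction. As far as we know, it has remained open since then whether $\Z_p$ can act effectively on a connected mod~$p$ cohomology manifold. The closest examples are the dimension-raising actions of Raymond and Williams \cite{RW} and Levin \cite{Le}, the free actions on Menger compacta of Dranishnikov \cite{Dr}, and the free action on a cell-like compactum of Bestvina and Edwards \cite{Ed}. These constructions do not provide local Poincar\'e duality.

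\medskip

We show that such actions exist for all $p\ge5$, and that they can be free. The results are Theorems~\ref{thm-main} and~\ref{thm-field}. Our starting point is the mechanism that B\"okstedt, Bruner, Lun{\o}e-Nielsen and Rognes \cite{BBLR}, following Ravenel, use to compare fixed points for the groups $C_{p^n}$. The power map $S(\lambda)\to S(\lambda^p)$ is equivariant of degree $p$, so the towers that it induces annihilate homology classes, and boundedness turns this into a vanishing theorem. We use joins of the same maps to annihilate the obstructions to equivariant constructions, at the price of enlarging the cyclic group at each step. In the limit the group becomes $\Z_p$. The cohomological form of the mechanism, Lemma~\ref{lem-power}, is classical. A related use of profinite groups, to produce null-homotopic equivariant maps, appears in \cite{CD}.

\medskip

The plan of obtaining a generalized manifold as a limit of better and better controlled Poincar\'e complexes is due to Bryant, Ferry, Mio and Weinberger \cite{BFMW}. We carry it out equivariantly and with chain complexes, using the geometric modules of \cite{PW} and the algebraic surgery of \cite{Ra}. The two main steps are Proposition~\ref{prop-realize}, which passes from a Poincar\'e chain complex to a space, and Proposition~\ref{prop-refine}, which passes back with arbitrarily fine control.

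\section{Statement of results}

We write $H^*$ for \v{C}ech cohomology and $H^*_c$ for its version with compact supports.

\begin{definition}\label{def-cm}
Let $R$ be a principal ideal domain. A \emph{closed oriented cohomology $n$-manifold over $R$} is a compact metrizable space $X$ of finite covering dimension, with $H^n(X;R)\cong R$, that has the following property. Each open neighborhood $U$ of a point $x$ contains an open neighborhood $V$ of $x$ such that the image of
$$
H^j_c(V;R)\longrightarrow H^j_c(U;R)
$$
is zero for $j\ne n$, and maps isomorphically onto $H^n(X;R)$ for $j=n$.
\end{definition}

Such a space is a connected orientable cohomology manifold in the sense of \cite[Ch.~I]{Bo}.

\begin{example}
A closed connected oriented manifold satisfies the definition over every $R$. The suspension of a lens space with fundamental group of order $q$ satisfies it over $\Z[1/q]$.
\end{example}

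\begin{theorem}\label{thm-main}
For every prime $p$ there is a closed oriented cohomology $10$-manifold $X$ over $\Z[1/6]$ with a continuous free action of $\Z_p$. Both $X$ and $X/\Z_p$ have covering dimension at most $12$, and $X$ has the $\Z[1/6]$-cohomology groups of $S^5\times S^5$.
\end{theorem}

\begin{theorem}\label{thm-field}
For every prime $p$ and every $n\ge10$, the group $\Z_p$ acts freely on a space that is a closed oriented cohomology $n$-manifold over every field of characteristic different from $2$ and $3$. In particular, for $p\ge5$ it acts freely on a compact connected cohomology $n$-manifold over $\F_p$.
\end{theorem}

Both theorems are proved at the end of Section~\ref{sec-proofs}. We obtain nothing with coefficients in $\F_2$ or $\F_3$, and we do not claim that $X$ is locally contractible.

The prime $3$ is inverted only for Lemma~\ref{lem-em} and Proposition~\ref{prop-realize}. The prime $2$ plays a larger role, since inverting it lets us keep the Witt classes of all our Poincar\'e complexes equal to zero. Informally, $X$ has local index $0$ in the sense of Quinn \cite{Qn}, whereas the local index of an integral ANR homology manifold is odd. This interpretation is not used in the proofs.

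\section{Constructions and proofs}\label{sec-proofs}

Put $G=\Z_p$, $G_l=\Z/p^l$ and $\Lambda=\Z[1/6]$. Chain complexes are over $\Lambda$, and $A[1]$ is the suspension of $A$. We write $C(Z)$ for the simplicial chains of $Z$, and $\Sym^2A$ for the symmetric summand of $A\otimes A$.

\begin{definition}
Let $\lambda_l$ be the standard faithful character of $G_l$, and let $P_l$ be the cellular chain complex of the free contractible $G_l$-space $S(\infty\lambda_l)$. It has one copy of $\Lambda[G_l]$ in each degree $\ge0$. The differentials are alternately $t-1$ and the norm $N_l$, where $t$ is the generator. For $s=p^{l'-l}$, the infinite join of the $s$-th power map $S(\lambda_{l'})\to S(\lambda_l)$ induces the chain map $P_{l'}\to P_l$ that is $s^k$ times the projection in degrees $2k$ and $2k+1$.

For a bounded complex $E$ of discrete $\Lambda[G]$-modules, put
$$
\HH_m(E)=\colim_l H_m\Hom_G(P_l,E).
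$$
This is the continuous hypercohomology of $G$ in degree $-m$.
\end{definition}

\begin{lemma}\label{lem-power}
For a discrete $\Lambda[G]$-module $M$ we have $H^j(G;M)=0$ for $j\ge3$. Hence a composite of three maps of bounded complexes, each zero on $H_m$, $H_{m+1}$ and $H_{m+2}$, is zero on $\HH_m$.
\end{lemma}

\begin{proof}
Represent a class of degree $2k$ or $2k+1$ by a cocycle on $P_l$, that is, by an element $x$ fixed by $p^lG$. Put $s=p^l$. On $P_{2l}$ the class is represented by $s^kx$. If the degree is $2k\ge4$, then $x$ is $G$-invariant and $s^kx=N_{2l}(s^{k-2}x)$. If the degree is $2k+1\ge3$, then $N_lx=0$, so $sx=(s-N_l)x$ lies in $(t-1)\Lambda[G_l]x$. In both cases we get a coboundary.

The hypercohomology spectral sequence now gives $\HH_m(E)$ a natural three-step filtration by subquotients of $H^j(G;H_{m+j}E)$, for $j=0,1,2$. This implies the second claim.
\end{proof}

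To keep track of estimates, we work with many complexes at once.

\begin{definition}
A \emph{family} $Y=(Y_i)_{i\in I}$ consists of finite connected simplicial complexes of dimension $\le12$, on each of which $G$ acts through a finite quotient, together with a function $\nu\colon I\to\N$. We require $Y_i$ to be the $\nu(i)$-fold barycentric subdivision of a simplicial $G$-complex. \emph{Almost all $i$} means all $i$ with $\nu(i)$ sufficiently large. We give $Y_i$ the path metric in which all simplices are standard.

The words \emph{small} and \emph{near} refer to bounds that hold uniformly for almost all $i$. For example,
\begin{equation}\label{eq-contr}
\text{every small set lies in a small contractible subcomplex}
\end{equation}
means that for each $r$ there is an $r'$ such that, for almost all $i$, every subset of $Y_i$ of diameter $\le r$ lies in a contractible subcomplex of diameter $\le r'$.
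\end{definition}

Statement \eqref{eq-contr} is true. Indeed, if $Y_i=\sd^tY_i^\flat$, then the barycentric coordinates of $Y_i^\flat$ vary by at most $(12/13)^t$ on each simplex of $Y_i$, and at each point one of them is at least $1/13$. So for $t$ large in terms of $r$, every set of diameter $\le r$ lies in an open vertex star of $Y_i^\flat$. The closed star has diameter bounded in terms of $t$.

\begin{definition}
A \emph{based module} on $Y$ is a collection of finitely generated free $\Lambda$-modules $F_i$, with each basis element placed at a point of $Y_i$. The \emph{support} of an element is the set of places of the basis elements occurring in it. A homomorphism has \emph{radius} $\le r$ if it moves supports by at most $r$. A collection of homomorphisms is \emph{controlled} if one $r$ works for almost all $i$. We identify collections that agree for almost all $i$.

A \emph{module} is the image of a controlled idempotent on a based module. Its \emph{generators} are the images of the basis elements, and supports and radii are measured in the ambient based module. To define a map on generators means to define it on the ambient basis and then restrict.

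For $g\in G$, let $gM$ be the module $M$ with its places moved by $g$. A \emph{lattice} is a module $M$ with a $G$-action, through a finite quotient on each $M_i$, such that the action maps $gM\to M$ have radius bounded independently of $g$ and $i$. Lattices and equivariant controlled maps form an idempotent complete exact category, in which a sequence is exact if it splits as a sequence of modules. The linear dual $M^*$, with the same places, gives an exact duality.

Let $\cU(Y)$ be the homotopy category of bounded complexes of modules. Let $\cD(Y)$ be the bounded derived category of lattices. It is obtained from bounded complexes of lattices by inverting the chain maps that become isomorphisms in $\cU(Y)$.
\end{definition}

For an object $A$ of either category, write $A\ge a$, $A\le b$ or $A\in[a,b]$ if $A$ is isomorphic in $\cU(Y)$ to a complex concentrated in the indicated degrees. These conditions are preserved by extensions and retracts. By cancelling split differentials at the two ends, we can represent an object of $\cD(Y)$ that lies in $[a,b]$ by lattices in degrees $a$ through $b$.

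We have $A\ge a$ if and only if every small cycle of degree $<a$ bounds a small chain near it. For the ``if'' part, split the lowest differential on generators, cancel, and repeat.

For a collection $l=(l_i)$ of sufficiently large integers and $T\in\cU(Y)$, define $\Ind T\in\cD(Y)$ by
$$
(\Ind T)_i=\bigoplus_{g\in G_{l_i}}gT_i.
$$

\begin{lemma}\label{lem-ind}
Suppose given finitely many objects and morphisms of $\cD(Y)$. For all large $l$, every morphism $T\to A$ in $\cU(Y)$ to one of these objects extends to a morphism $\Ind T\to A$ in $\cD(Y)$. The extension is additive, natural in $T$, and compatible with the given morphisms. The dual statement holds for morphisms $A\to T$.
\end{lemma}

\begin{proof}
Represent the given morphisms by zigzags of chain maps, and take $l$ so large that $p^{l_i}G$ acts trivially on $Y_i$ and on all complexes involved. For such a complex $A$, restriction to $T$ is a bijection from equivariant controlled chain maps $\Ind T\to A$ to controlled chain maps $T\to A$, and likewise for homotopies. Dualize for the last claim.
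\end{proof}

In particular, if $T\to A\to B$ is zero in $\cU(Y)$, then $\Ind T\to A\to B$ is zero in $\cD(Y)$ for large $l$.

Let $\Hom_r(A,B)_i$ be the $G$-subcomplex of $\Hom_\Lambda(A_i,B_i)$ generated by the maps of radius $\le r$. Write $\prod'$ for the product over $i$ modulo agreement for almost all $i$.

\begin{lemma}\label{lem-hom}
There is a natural isomorphism
$$
\Hom_{\cD(Y)}(A,B)\cong\colim_r{\prod_i}'\,\HH_0(\Hom_r(A,B)_i).
$$
This group is zero if $A\le b$ and $B\ge b+3$.
\end{lemma}

\begin{proof}
The right hand side is the colimit over $l=(l_i)$ of the groups of controlled equivariant homotopy classes of maps $P_l\otimes A\to B$. It is cohomological in each variable. The terms of $P_l\otimes A$ are induced, so it vanishes if $A$ or $B$ is zero in $\cU(Y)$. This gives a map from left to right.

Conversely, since $B$ is bounded, each map or homotopy factors through $(\tau_{\le t}P_l)\otimes A$, for a $t$ independent of $i$. This complex of lattices maps to $A$ by an isomorphism in $\cD(Y)$. The two constructions are inverse because the two projections $P_l\otimes P_l\to P_l$ are equivariantly homotopic.

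For the last claim we may assume that $\Hom_r(A,B)$ is concentrated in degrees $\ge3$, and apply Lemma~\ref{lem-power}.
\end{proof}

\begin{definition}
Put $DA=A^*[10]$. A \emph{Poincar\'e complex} is an object $C$ of $\cD(Y)$ with a symmetric isomorphism $\phi\colon DC\to C$. Let $H(L)=L\oplus DL$ be the hyperbolic complex. The group $GW(Y)$ is the Grothendieck group of Poincar\'e complexes under orthogonal sum, modulo the relations $[C]=[H(L)]$ for $L$ a Lagrangian of $C$. The hyperbolic construction gives a homomorphism $H\colon K_0(\cD(Y))\to GW(Y)$, with $H(DL)=H(L)$.
\end{definition}

We use two standard facts, both with $2$ invertible. The first is that the Grothendieck--Witt groups of an idempotent complete exact category with duality agree with those of its bounded derived category \cite{Sc1}, \cite{Sc2}. Thus placing lattices in degree $5$ identifies $GW(Y)$ with the group defined in the same way from nonsingular skew forms on lattices.

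The second is algebraic surgery \cite[\S4]{Ra}. Let $(C,\phi)$ be Poincar\'e, let $\alpha\colon C\to E$ have fiber $A$, and let $L\to A$ be a morphism such that $L\to C\cong DC\to DL$ is zero. Then $C\to DL$ extends over the cone $C/L$, in such a way that $C_1=\fib(C/L\to DL)$ has a Poincar\'e structure $\phi_1$. With $\alpha_1\colon C_1\to C/L\to E$ we have
\begin{equation}\label{eq-surgery}
\begin{gathered}
\fib(\alpha_1)\cong\fib(A/L\to DL),\\
\alpha_1\phi_1D\alpha_1=\alpha\phi D\alpha,\qquad [C_1]=[C]-H(L).
\end{gathered}
\end{equation}
Explicitly, after replacing $C$ and $L$ by equivalent complexes, the maps and the null-homotopy exist on the chain level, and we symmetrize the form and the null-homotopy. Then $C_1=L[1]\oplus C\oplus DL[-1]$ with a twisted differential. The subcomplex $C\oplus DL[-1]$ is a Lagrangian of $C_1\perp-C$ with quotient $C/L$, which gives the last two formulas.

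\begin{definition}
A \emph{model} on $Y$ is a Poincar\'e complex $(C,\phi)$ with a morphism $\alpha\colon C\to C(Y)$ in $\cD(Y)$, such that
$$
\fib(\alpha)\ge4\qquad\text{and}\qquad[C]=0\in GW(Y).
$$
\end{definition}

We represent a model by lattices in degrees $\ge0$. Through $\alpha$ it has an augmentation $C_0\to\Lambda$, which is $G$-invariant because it factors through $H_0$. By \eqref{eq-contr} and the bound on $\fib(\alpha)$,
\begin{equation}\label{eq-acyc}
\parbox{.8\textwidth}{near every point, $C$ has a small $0$-chain of augmentation $1$, and every small reduced cycle of degree $\le3$ bounds a small chain near it.}
\end{equation}

For an augmented complex $B$ in degrees $\ge0$, let $W(B)$ be the simplicial set of augmentation-preserving chain maps $u\colon C(\Delta^k)\to B$. Evaluation on the top simplex is a chain map $e\colon C(W(B))\to B$. With $\Delta$ the symmetrized Alexander--Whitney diagonal, put
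$$
\theta=(e\otimes e)\Delta\colon C(W(B))\longrightarrow\Sym^2B.
$$

\begin{lemma}\label{lem-em}
If $B$ is finitely generated and free, with surjective augmentation and no reduced homology in degrees $\le3$, then the cone of $\theta$ has no homology in degrees $\le12$.
\end{lemma}

\begin{proof}
Up to homotopy $B=\Lambda\oplus(A\otimes\Lambda)$, with $A$ a finitely generated free $\Z$-complex in degrees $\ge4$. Let $M$ be the simplicial abelian group corresponding to $A$, and put $M_\Lambda=M\otimes\Lambda$. The map $M\to M_\Lambda=W(B)$ is a $\Lambda$-homology equivalence. By the Eilenberg--Zilber theorem we may therefore replace $\theta$ by
$$
\Lambda[M]\longrightarrow\Sym^2(\Lambda\oplus M_\Lambda),\qquad[m]\longmapsto(1,m)\otimes(1,m).
$$
Let $I$ be the augmentation ideal of $\Lambda[M]$, so that $I^k/I^{k+1}=\Sym^kM_\Lambda$. The displayed map is onto, with kernel $I^3$.

For $k=3,4$, the simplicial module $\Sym^kM_\Lambda$ is a summand of $M_\Lambda^{\otimes k}$, and so has no homotopy below degree $12$. For $k\ge5$ it has none below degree $4+2k-2\ge12$, by Dold and Puppe \cite[\S12]{DP}. Finally, $I$ is connected and degreewise generated by a regular sequence, so $I^k$ has no homotopy below degree $k$, by Quillen's convergence theorem \cite[\S6]{Qu}. Hence $I^3$ has no homotopy below degree $12$.
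\end{proof}

\begin{definition}
Let $Y'$ and $Y$ be families with the same $I$ and $\nu$. A collection of continuous $G$-maps $f\colon Y_i'\to Y_i$ is \emph{highly connected} if it takes simplices to small sets, and if the preimage of each small ball lies in a nonempty $3$-connected subcomplex whose image is near that ball.
\end{definition}

Applying $f$ to the places of basis elements defines functors $f_!$ on $\cU$ and $\cD$. They commute with $D$ and $\Ind$.

\begin{proposition}\label{prop-realize}
Let $(C,\phi,\alpha)$ be a model on $Y$, and let $k\ge1$. For almost all $i$ there are an integer $l_i\ge k$, a finite connected free simplicial $G_{l_i}$-complex $Z_i$ of dimension $\le12$, and a $G$-map $f\colon Z_i\to Y_i$, with the following property.

Put $Y'_{(i,j)}=\sd^jZ_i$ for all $j\ge\nu(i)$. Reindex $Y$ and $C$ by these pairs, and set $\nu(i,j)=\nu(i)$. Then $f\colon Y'\to Y$ is highly connected. There are a symmetric morphism $\zeta\colon DC(Y')\to C(Y')$ in $\cD(Y')$ and an equivariant controlled augmentation-preserving chain map $\rho\colon f_!C(Y')\to C$, such that
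\begin{equation}\label{eq-degree}
\rho\circ f_!\zeta\circ D\rho=\phi\qquad\text{and}\qquad\fib(\rho)\ge8.
\end{equation}
\end{proposition}

\begin{proof}
We omit the index $i$. Choose $l\ge k$ such that $p^lG$ acts trivially on $Y$ and $C$.

\emph{The fundamental class.}
Call a subcomplex $B\subset C$ \emph{$r$-small} if each of its $G$-translates has support of diameter $\le r$. Let $W_r=\bigcup W(B)$ and $S_r=\sum\Sym^2B$, taken over the $r$-small $B$. A tensor supported near the diagonal is a sum of tensors of nearby generators. So Lemma~\ref{lem-hom} represents $\phi$ by classes in $\HH_{10}(S_r)$, for one $r$.

Let $Z_r$ be the $12$-skeleton of the $\Delta$-complex underlying $W_r\times EG_l$, and let $E_r$ be the cone of $\theta\colon C(Z_r)\to S_r$. We claim that for each $r$ there is an $r'$ such that $E_r\to E_{r'}$ is zero on homology in degrees $\le12$, for almost all $i$.

By \eqref{eq-acyc}, we can attach generators of degrees $0,\dots,4$ to any small $B$ and factor its inclusion in a larger small subcomplex through a complex as in Lemma~\ref{lem-em}. Thus every small cycle of degree $\le12$ in the cone bounds a small chain near it. The cone is generated by simplices and by symmetrized tensors of generators. On the small generators $x$ of degree $\le12$ we can now choose, by induction on the degree, small chains $h(x)$ near $x$ with $dh(x)=x-h(dx)$. This proves the claim.

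By Lemma~\ref{lem-power}, the image of $\phi$ in $\HH_{10}(E_r)$ vanishes after three such enlargements of $r$. Then $\phi=\theta(z)$ with $z\in\HH_{10}(C(Z_r))$. The class $z$ comes from a finite invariant subcomplex $Z$. With $\rho$ the evaluation map we have
\begin{equation}\label{eq-z}
(\rho\otimes\rho)\Delta(z)=\phi.
\end{equation}

We will enlarge and subdivide $Z$. At each subdivision we compose $\rho$ with an equivariant chain approximation to the identity. Since $G_l$ acts freely, the acyclic carrier theorem shows that \eqref{eq-z} persists, for any equivariant symmetric diagonal carried by simplices. The bounds do not depend on how fine the subdivision is. To begin with, subdivide $Z$ twice, making it an ordered simplicial complex.

\emph{The map $f$.}
Write $Y=\sd^tY^\flat$ for a large fixed $t$. For each vertex $v$ of $Z$ choose, equivariantly, a vertex $f(v)$ of $Y^\flat$ whose open star contains the $r$-neighborhood of the support of $\rho(v)$. For the vertices of a simplex these stars meet, so $f$ is simplicial. Add free orbits of vertices to make $f$ onto on vertices. Then add, as a $q$-simplex of a $\Delta$-complex, every tuple $(v_0,\dots,v_q)$ with $q\le4$ that is not yet present and whose image spans a simplex. By \eqref{eq-acyc}, the map $\rho$ extends equivariantly, and with control, over the new simplices.

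If tuples of all lengths were allowed, the preimage of each closed simplex would be contractible, and so the preimage of any subcomplex of $Y^\flat$ would be homotopy equivalent to it. Our complex has the same $4$-skeleton. It is therefore connected, and preimages of contractible subcomplexes of $Y^\flat$ are $3$-connected. By \eqref{eq-contr}, the map $f$ is highly connected. Subdivide twice again.

\emph{The fiber of $\rho$.}
Since $\phi$ is invertible, \eqref{eq-z} shows that $\rho$ has a section. Hence $\fib(\rho)$ is a summand of $f_!C(Z)$ with zero augmentation. Its small cycles of degree $\le3$ bound nearby, so $\fib(\rho)\ge4$.

Suppose that $\fib(\rho)\ge q$, where $4\le q\le7$. Choose a based module $L$ and a map $L[q]\to\fib(\rho)$ in $\cU(Y)$ whose cone is $\ge q+1$. Each basis element gives a $q$-cycle $a$, lying in a $3$-connected subcomplex $S\subset Z$ with small image, and a nearby chain $b$ of $C$ with $db=\rho(a)$.

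The Hurewicz map $\pi_q(S)\otimes\Lambda\to H_q(S;\Lambda)$ is onto. This follows from Freudenthal's theorem, since the first three positive stable stems are killed by $24$. After multiplying $(a,b)$ by a unit and changing it by a boundary, we may thus assume that $a$ is represented by a map $S^q\to S$. Attach a free orbit of $(q+1)$-cells along this map. Extend $\rho$ using $b$, extend $f$ using \eqref{eq-contr}, and triangulate. Doing this for all basis elements gives $\fib(\rho)\ge q+1$. The new cells have small images and dimension $\ge5$, so $f$ stays highly connected.

After four steps $\fib(\rho)\ge8$. On each subdivision of the resulting complex $Z$, let $\zeta$ be the morphism that corresponds to $\Delta(z)$ under Lemma~\ref{lem-hom}. It is controlled over $Y'$, and \eqref{eq-z} gives \eqref{eq-degree}.
\end{proof}

In the next four statements $f\colon Y'\to Y$ is any highly connected map. Write $\cD=\cD(Y)$ and $\cD'=\cD(Y')$, and similarly for $\cU$. An object over $Y'$ is \emph{negligible} if $f_!$ takes it to zero. A morphism is a \emph{weak equivalence} if its cone is negligible. We will also use shifted versions of these statements.

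\begin{lemma}\label{lem-cycle}
Let $B\in\cU'$ with $B\ge0$, let $L$ be a based module on $Y$, and let $0\le q\le3$. Every morphism $u\colon L[q]\to f_!B$ in $\cU$ is isomorphic, over $f_!B$, to the image under $f_!$ of a morphism $L'\to B$ with $L'\in[-1,q]$.
\end{lemma}

\begin{proof}
Take $B$ in degrees $\ge0$. There is a chain map $\delta\colon B\to C(Y')\otimes B$ that is a section of the augmentation, and takes each generator to a tensor supported near it. Indeed, on a generator $x$ put, inductively,
$$
\delta(x)=v\otimes x+(h\otimes1)\delta(dx).
$$
Here $h$ contracts, to a vertex $v$, the chains of a small contractible subcomplex near $x$ that carries the first factors of $\delta(dx)$.

Let $x$ be a basis element of $L$. The cycle $\delta u(x)$ lies in $C(S^{(q)})\otimes B$, where $S$ is a $3$-connected subcomplex whose image is near $x$. The inclusion of the skeleton $S^{(q)}$ extends to a simplicial map $T_x\to S$, where $T_x$ is the cone on $S^{(q)}$, subdivided relative to its base.

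Let $L'=\bigoplus_xC(T_x)^*[q]$, with basis elements placed at their images in $Y'$. Slant product with the cycles $\delta u(x)$ is a controlled chain map $L'\to B$. It takes the unit cocycle of $T_x$ to $u(x)$. These unit cocycles define an isomorphism $L[q]\to f_!L'$ in $\cU$, because each $T_x$ is contractible and has small image in $Y$.
\end{proof}

The next lemma is an algebraic form of Whitehead's cell trading.

\begin{lemma}\label{lem-trade}
Let $E\in\cD'$.
\begin{enumerate}
\item[(a)] If $f_!E\ge a$, there is a weak equivalence $E\to E_1$ with $E_1\ge a$.
\item[(b)] Let $B\to E\to A$ be morphisms with $f_!E\in[a,b]$, $a<b$, $B\le b-1$ and $A\ge a+1$. Then $E$ is connected by weak equivalences, under $B$ and over $A$, to an object in $[a,b]$.
\item[(c)] The classes of negligible objects form a subgroup $J\subset K_0(\cD')$, generated by the classes of negligible objects in $[4,5]$.
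\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $E$ is concentrated in degrees $\ge c$ and that $f_!E\ge c+1$. Choose a split surjection $F\to E_c$ from a based module, and form the triangle
$$
F[c]\to E\to Q\to F[c+1]
$$
in $\cU'$. Then $Q\ge c+1$, and $f_!Q\to f_!F[c+1]$ has a section. Lemma~\ref{lem-cycle}, with $q=0$, gives $L'\in[c,c+1]$ and a morphism $L'\to Q$ whose composite to $F[c+1]$ is a weak equivalence. The fiber $T$ of this composite is negligible and lies in $[c,c+1]$, and $F[c]\to E$ factors through a morphism $T\to E$. Hence the cone of $\Ind T\to E$ is $\ge c+1$. Iteration proves (a).

In (b) this step is only needed for $c\le a-1$. Then $T\to A$ is zero in $\cU'$, so $E\to A$ extends over the cone by Lemma~\ref{lem-ind}. The new terms have degrees $\le a+1\le b$. The dual step lowers the top degree to $b$, preserves the morphism from $B$, and introduces terms of degrees $\ge b-1\ge a$. This proves (b).

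Each step changes the class of $E$ by that of a negligible two-term complex. So (c) follows from (b) with $A=B=0$.
\end{proof}

\begin{lemma}\label{lem-approx}
Let $B\in\cD'$, and let $K\in\cD$ with $K\ge0$. Suppose that $u\colon f_!B\to K$ has a section in $\cU$. Then there is a morphism $B\to E$, with $E\ge0$, such that $u$ extends to $\bar u\colon f_!E\to K$ with $\fib(\bar u)\ge4$.
\end{lemma}

\begin{proof}
If the lowest term $B_c$ has $c<0$, then $u$ extends over the cone of $\Ind B_c[c]\to B$, by Lemma~\ref{lem-ind}. So we may assume that $B\ge0$. The section then shows that $\fib(u)\ge0$.

Suppose that $\fib(u)\ge q$, where $0\le q\le3$. Choose a based module $L$ and a morphism $L[q]\to\fib(u)$ in $\cU$ with cone $\ge q+1$. Use Lemma~\ref{lem-cycle} to lift its composite to $f_!B$ to a morphism $L'\to B$. By Lemma~\ref{lem-ind}, the image of $\Ind L'\to B$ under $f_!$ is the composite $\Ind L[q]\to\fib(u)\to f_!B$. Hence $u$ extends over $B/\Ind L'$ with fiber $\ge q+1$. Since $B/\Ind L'\ge0$, we can iterate.
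\end{proof}

\begin{proposition}\label{prop-lift}
Let $A,B\in\cD'$, with $B\le0$ and $f_!A\ge0$.
\begin{enumerate}
\item[(a)] Every morphism $u\colon f_!B\to f_!A$ equals $(f_!e)^{-1}f_!u'$, for a weak equivalence $e\colon A\to A_1$ and a morphism $u'\colon B\to A_1$.
\item[(b)] Every $v\colon B\to A$ with $f_!v=0$ factors through a negligible object.
\item[(c)] Every lattice $M$ on $Y$ is an equivariant direct summand of $f_!M'$, for some lattice $M'$ on $Y'$.
\end{enumerate}
\end{proposition}

Part (c) is analogous to Carlson's theorem \cite{Ca} on summands of modules filtered by induced modules.

\begin{proof}
For (a), apply Lemma~\ref{lem-approx} to $(1,u)\colon f_!(A\oplus B)\to f_!A$. For (b), apply it to an extension of the identity of $f_!A$ over the cone of $f_!v$. In both cases we get $A\to E$ and a retraction $\bar u\colon f_!E\to f_!A$, so that
$$
f_!(E/A)\cong\fib(\bar u)\ge4.
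$$
Choose a weak equivalence $E/A\to T$ with $T\ge4$, and put $A_1=\fib(E\to T)$. The octahedral axiom gives a weak equivalence $e\colon A\to A_1$ over $E$.

In case (a), the composite $B\to E\to T$ is zero by Lemma~\ref{lem-hom}, so $B\to E$ lifts to $u'\colon B\to A_1$. The retraction $\bar u$ restricts to the inverse of $f_!e$, which gives the formula. In case (b), the morphism $ev$ vanishes in $E$, so it factors through $T[-1]\ge3$. Thus $ev=0$ by Lemma~\ref{lem-hom}, and $v$ factors through $\fib(e)$.

For (c), note that every point of $Y$ is near the image of $f$. So there are a based module $F$ on $Y'$ and a split surjection of modules $f_!F\to M$. Applying Lemma~\ref{lem-approx} to $f_!\Ind F\to M$ gives $E\ge0$ and a morphism $f_!E\to M$, which has a section in $\cD$ by Lemma~\ref{lem-hom}. If the top term $E_b$ has $b>0$, then the fiber of $E\to\Ind E_b[b]$ lies in $[0,b-1]$, and the section lifts to it by Lemma~\ref{lem-ind}. After finitely many steps $E$ is a lattice.
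\end{proof}

\begin{proposition}\label{prop-refine}
In the situation of Proposition~\ref{prop-realize}, there is a model $(C',\phi',\alpha')$ on $Y'$ such that $\rho\circ f_!\alpha'\colon f_!C'\to C$ is an isomorphism in $\cD$.
\end{proposition}

\begin{proof}
\emph{Surgery below the middle dimension.}
Start with the hyperbolic complex $C_0=C(Y')\oplus DC(Y')$ and the morphism $\alpha_0=(1,\zeta/2)\colon C_0\to C(Y')$. Then $\alpha_0\phi_0D\alpha_0=\zeta$.

Suppose that $A=\fib(\alpha_0)$ has lowest term $A_q$, with $q\le4$. The induced morphism $A_q[q]\to D(A_q[q])$ is zero in $\cU'$ for degree reasons. By Lemma~\ref{lem-ind} we can therefore do surgery on $L=\Ind A_q[q]$. Both $A/L$ and $DL[-1]$ are $\ge q+1$. By \eqref{eq-surgery}, finitely many such surgeries give
$$
\fib(\alpha_0)\ge5,\qquad\alpha_0\phi_0D\alpha_0=\zeta,\qquad[C_0]=H(M_1)-H(M_2),
$$
where $M_1$ and $M_2$ are lattices on $Y'$. In this proof all lattices are placed in degree $5$.

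By \eqref{eq-degree}, the morphism $g_0=\rho\circ f_!\alpha_0$ carries $f_!\phi_0$ to $\phi$. So there is an orthogonal splitting $f_!C_0\cong C\perp K$ with $K=\fib(g_0)$. The fibers of $f_!\alpha_0$ and $\rho$ are $\ge5$, hence $K\ge5$, and $K\cong DK\le5$. Thus $K$ is a lattice with a nonsingular skew form. Since $[C]=0$,
\begin{equation}\label{eq-class}
[K]+H(f_!M_2)=H(f_!M_1).
\end{equation}

\emph{A Lagrangian.}
The differences of two metabolic forms with isomorphic Lagrangians make up the subgroup of relations in the Grothendieck--Witt group of lattices. Any form $U$ is a summand of $U\perp-U\cong H(U)$. Hence \eqref{eq-class} gives an isometry
$$
K\perp H(f_!M_2)\perp N_1\cong H(f_!M_1)\perp N_2,
$$
where $N_1$ and $N_2$ have Lagrangians isomorphic to one lattice. By Proposition~\ref{prop-lift}(c) we may add the same hyperbolic form to both, and assume that this lattice is $f_!Q$ for a lattice $Q$ on $Y'$. Choose also lattices $V$ and $M_3$ with $N_1\oplus V\cong f_!M_3$. Adding $-N_1\perp H(V)$ to the isometry, we see that
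$$
K_1=K\perp f_!H(M_2\oplus M_3)
$$
has a Lagrangian $L\cong f_!(M_1\oplus Q\oplus Q)\oplus V$.

Say that an object of $\cD$ \emph{lifts with class} $\mu\in K_0(\cD')/J$ if it is isomorphic to the image of an object of class $\mu$. If $B\le5$ and $A\ge5$ lift, then so does the cone of any morphism $B\to A$, with the difference of the two classes. This follows from Lemma~\ref{lem-trade}(b) and Proposition~\ref{prop-lift}(a). Thus the extension $N_1$ lifts with class $[Q]+[DQ]$, and then $V$ lifts with class $[M_3]-[Q]-[DQ]$. So $L\cong f_!L'$, where
$$
[L']\equiv[M_1]+[M_3]+[Q]-[DQ]\pmod J.
$$

Put $C_1=C_0\perp H(M_2\oplus M_3)$, and extend $\alpha_0$ by zero to $\alpha_1$. Then $A_1=\fib(\alpha_1)\ge5$, the fiber of $\rho\circ f_!\alpha_1$ is $K_1$, and
\begin{equation}\label{eq-balance}
[C_1]-H(L')\in H(J).
\end{equation}
This remains true when $L'$ is changed by weak equivalences.

\emph{Surgery on the Lagrangian.}
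The composite $L\to K_1\to\fib(\rho)$ is zero by Lemma~\ref{lem-hom}, since $L\le5$ and $\fib(\rho)\ge8$. So $L\to K_1$ factors through $f_!A_1$. Apply Proposition~\ref{prop-lift}(a), after arranging that $L'\le5$, and take a homotopy pullback. After changing $L'$ by a weak equivalence, this factorization comes from a morphism $L'\to A_1$. By Lemma~\ref{lem-trade}(b) we may take $L'\in[4,5]$.

The induced morphism $v\colon L'\to DL'$ has $f_!v=0$, because $L$ is isotropic. By Proposition~\ref{prop-lift}(b) and Lemma~\ref{lem-trade}(b), it factors through a negligible object $T\in[4,6]$. Replace $L'$ by the fiber of $L'\to T$. Now $L'\in[3,5]$ and $v=0$.

Do surgery on $L'$, and call the result $(C_2,\phi_2,\alpha_2)$. Both $A_1/L'$ and $DL'[-1]$ are $\ge4$, so $\fib(\alpha_2)\ge4$. The fiber of $\rho\circ f_!\alpha_2$ is the fiber of a morphism $K_1/L\to DL$ extending the morphism $K_1\to DL$ given by the form. These objects are lattices in degree $5$, so the extension is unique. It is an isomorphism because $L$ is a Lagrangian. Hence $\rho\circ f_!\alpha_2$ is an isomorphism.

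Finally, \eqref{eq-surgery}, \eqref{eq-balance} and Lemma~\ref{lem-trade}(c) give $[C_2]=H(T_1)-H(T_2)$, with negligible $T_1,T_2\in[4,5]$. Put
$$
C'=C_2\perp H(T_1[1]\oplus T_2),
$$
and extend $\alpha_2$ by zero. The added summand is negligible and lies in $[4,6]$, and $[C']=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
\emph{The families.}
Let $Y^0$ be the family of points indexed by $I_0=\N$, with $\nu(i)=i$. The complex $H(\Lambda)\perp H(\Lambda[5])$, with trivial action and with $\alpha$ the projection to degree $0$, is a model on $Y^0$.

Given a model on $Y^k$, apply Propositions~\ref{prop-realize} and~\ref{prop-refine} with all $l_i\ge k+1$. Their conclusions are witnessed by finitely many controlled maps and homotopies. Choose $b_k\ge2$ so that these are all defined for $\nu(i)\ge b_k$. We also require $b_k$ to bound, for such $i$, the following quantities measured in $Y^k_i$:
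\begin{itemize}
\item the radii of the idempotents and differentials of $C$, and of chain maps representing $\alpha$ and $\rho$;
\item the radii of the equivalences $\phi$ and $\rho\circ f_!\alpha'$ in $\cU$, of inverses to them, and of the associated homotopies;
\item the distance within which \eqref{eq-acyc} provides a $0$-chain of augmentation $1$.
\end{itemize}
Let $Y^{k+1}$ consist of the complexes $\sd^jZ_i$ with $\nu(i)\ge b_k$ and $j\ge\nu(i)$, now with the new function $\nu(i,j)=j$. The data that make $C'$ a model are defined, with uniform bounds, on every member of this family. So $C'$ is a model on $Y^{k+1}$, and the induction continues.

\emph{The tower.}
We select one member $X_k$ of each family. Suppose that the polyhedron $X_k=|Z_i|$ has been selected and embedded in a finite-dimensional subspace of Hilbert space, but that its subdivision has not yet been chosen. Choose $0<\eps_k\le\eps_{k-1}/2$ so that every subset of $X_k$ of diameter $\le\sqrt{\eps_k}$ lies in a contractible subcomplex of diameter $\le\eps_{k-1}$, in one fixed iterated barycentric subdivision. Then choose $j\ge\max(b_k,\nu(i))$ so large that $\sd^jZ_i$ refines this subdivision, that $f_{k-1}\colon X_k\to X_{k-1}$ has a simplicial approximation, and that points at simplicial distance $\le b_k$ have distance $\le\eps_k$.

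The index $(i,j)$ determines the polyhedron $X_{k+1}$ and the map $f_k\colon X_{k+1}\to X_k$. Embed $X_{k+1}$ by means of $f_k$ and a small embedding in new coordinates, so that $f_k$ moves points by at most $\eps_k$. We start with $X_0$ a point of index $\ge b_0$, and $\eps_0=1$.

Let $X=\lim_kX_k$. It is a nonempty compact subset of Hilbert space, and the projection to $X_k$ moves points by at most $2\eps_k$. The group $G$ acts continuously. It acts freely, since its stabilizers in $X_k$ lie in $p^kG$. Both $X$ and $X/G=\lim_kX_k/G$ are limits of polyhedra of dimension $\le12$, and so have dimension $\le12$.

\emph{The cohomology.}
From now on we ignore the action and measure distances in Hilbert space. The symbol $O(\eps)$ denotes a quantity bounded by an absolute constant times $\eps$. We have augmented complexes $C_k$ and augmentation-preserving maps
$$
\cdots\longrightarrow C_{k+1}\xrightarrow{\alpha_{k+1}}C(X_{k+1})\xrightarrow{\rho_k}C_k\xrightarrow{\alpha_k}C(X_k)\longrightarrow\cdots.
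$$
The maps $\rho_k\alpha_{k+1}$ and $\phi_k\colon DC_k\to C_k$ are chain equivalences. They have radius $O(\eps_k)$, as do their inverses and homotopies. Summing a geometric series, the same holds for every composite $C_l\to C_k$.

For large $k$, the acyclic carrier theorem gives a homotopy of radius $O(\eps_{k-1})$ from $\alpha_k\rho_k$ to the chain map induced by the simplicial approximation of $f_k$. To have it for all $k$, and with radius $O(\eps_k)$, one constructs it on the family $Y^k$ using \eqref{eq-contr} and includes it among the data bounded by $b_k$; we assume this has been done. By continuity of \v{C}ech cohomology,
$$
H^*(X;\Lambda)\cong\colim_kH^*(C_k)\cong H^*(C_l)\cong H^*(S^5\times S^5;\Lambda)
$$
for every $l$.

We claim that, for large $m$ and all $l>m$, a reduced cycle of $C_l$ supported in a ball $B(x,\eps_{m+1})$ bounds a chain supported in $B(x,O(\eps_m))$. Indeed, its image in $C(X_{m+1})$ has support of diameter $O(\eps_{m+1})\le\sqrt{\eps_{m+1}}$. So the image bounds in a subcomplex of diameter $\le\eps_m$. Now apply $\rho_m$ and the inverse of the equivalence $C_l\to C_m$.

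Let $x\in X$, and let $U$ be an open neighborhood of $x$ in $X$. For large $m$, put $s=\eps_{m+1}/2$ and $V=X\cap B(x,s)$. The sets $A_l=\{y\in X_l:|y-x|\ge s-2\eps_l\}$ form a tower with limit $X\smallsetminus V$. Hence
$$
H_c^j(V;\Lambda)=\colim_lH^j(X_l,A_l;\Lambda).
$$
A class in this group is thus represented, for arbitrarily large $l$, by a simplicial cocycle $\eta$ on $X_l$ supported in $B(x,s)$. Put $\xi=\alpha_l^*\eta$. Then $\phi_l(\xi)$ is a cycle of degree $10-j$ supported in $B(x,\eps_{m+1})$.

This cycle is reduced if $j\ne10$. It is also reduced if $j=10$ and the class vanishes in $H^{10}(X;\Lambda)\cong H_0(C_l)\cong\Lambda$. In these cases the claim shows that $\xi$ is the coboundary of a cochain supported in $B(x,O(\eps_m))$. The same is then true of $\rho_l^*\xi$, and of the pullback of $\eta$ to $X_{l+1}$. If $m$ is large enough in terms of $U$, the class therefore vanishes in $H_c^j(U;\Lambda)$.

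Finally, $C_l$ has a $0$-chain of augmentation $1$ within $O(\eps_l)$ of $x$. Its image under $\rho_l^*\phi_l^{-1}$ is a cocycle, supported within $O(\eps_l)$ of $x$, that generates $H^{10}(X;\Lambda)$. So $H_c^{10}(V;\Lambda)\to H^{10}(X;\Lambda)$ is onto. This verifies Definition~\ref{def-cm}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-field}]
Let $X$ be as in Theorem~\ref{thm-main}. At each point $x$, the inverse system of the groups $H_c^*(U;\Lambda)$, for $U\ni x$, is pro-isomorphic to the free module $H^{10}(X;\Lambda)$ placed in degree $10$. By the universal coefficient theorem, the same holds over every field in which $6$ is invertible. By the K\"unneth theorem, $X\times(S^1)^{n-10}$ has the corresponding property in degree $n$. Let $\Z_p$ act on the first factor.
\end{proof}

\begin{thebibliography}{BFMW}

\bibitem[BBLR]{BBLR} M. B\"okstedt, R. R. Bruner, S. Lun{\o}e-Nielsen and J. Rognes, \emph{On cyclic fixed points of spectra}, Math. Z. \textbf{276} (2014), 81--91.

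\bibitem[Bo]{Bo} A. Borel et al., \emph{Seminar on transformation groups}, Ann. of Math. Studies 46, Princeton, 1960.

\bibitem[BRW]{BRW} G. E. Bredon, F. Raymond and R. F. Williams, \emph{$p$-adic groups of transformations}, Trans. Amer. Math. Soc. \textbf{99} (1961), 488--498.

\bibitem[BFMW]{BFMW} J. Bryant, S. Ferry, W. Mio and S. Weinberger, \emph{Topology of homology manifolds}, Ann. of Math. \textbf{143} (1996), 435--467.

\bibitem[Ca]{Ca} J. F. Carlson, \emph{Cohomology and induction from elementary abelian $p$-subgroups}, Q. J. Math. \textbf{51} (2000), 169--181.

\bibitem[CD]{CD} A. Chirvasitu and A. D\k{a}browski, \emph{Nullhomotopic equivariant shifts and Borsuk--Ulam-compatible compact abelian groups}, arXiv:2610.10111.

\bibitem[DP]{DP} A. Dold and D. Puppe, \emph{Homologie nicht-additiver Funktoren. Anwendungen}, Ann. Inst. Fourier \textbf{11} (1961), 201--312.

\bibitem[Dr]{Dr} A. N. Dranishnikov, \emph{On free actions of zero-dimensional compact groups}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{52} (1988), 212--228.

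\bibitem[Ed]{Ed} R. D. Edwards, \emph{Some remarks on the Hilbert--Smith conjecture}, lecture notes, 1999.

\bibitem[Le]{Le} M. Levin, \emph{On $p$-adic actions raising dimension by $2$}, arXiv:1910.01476.

\bibitem[OA]{OA} OpenAI, \emph{The Hilbert--Smith conjecture in every finite dimension}, preprint, September 2026, github.com/openai/math.

\bibitem[Pa]{Pa} J. Pardon, \emph{The Hilbert--Smith conjecture for three-manifolds}, J. Amer. Math. Soc. \textbf{26} (2013), 879--899.

\bibitem[PW]{PW} E. K. Pedersen and C. A. Weibel, \emph{A nonconnective delooping of algebraic $K$-theory}, Lecture Notes in Math. 1126, Springer, 1985, 166--181.

\bibitem[Qu]{Qu} D. Quillen, \emph{On the (co-)homology of commutative rings}, Proc. Sympos. Pure Math. 17, Amer. Math. Soc., 1970, 65--87.

\bibitem[Qn]{Qn} F. Quinn, \emph{An obstruction to the resolution of homology manifolds}, Michigan Math. J. \textbf{34} (1987), 285--291.

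\bibitem[Ra]{Ra} A. Ranicki, \emph{The algebraic theory of surgery I. Foundations}, Proc. London Math. Soc. \textbf{40} (1980), 87--192.

\bibitem[RW]{RW} F. Raymond and R. F. Williams, \emph{Examples of $p$-adic transformation groups}, Ann. of Math. \textbf{78} (1963), 92--106.

\bibitem[Sc1]{Sc1} M. Schlichting, \emph{The Mayer--Vietoris principle for Grothendieck--Witt groups of schemes}, Invent. Math. \textbf{179} (2010), 349--433.

\bibitem[Sc2]{Sc2} M. Schlichting, \emph{Hermitian $K$-theory, derived equivalences and Karoubi's fundamental theorem}, J. Pure Appl. Algebra \textbf{221} (2017), 1729--1844.

\bibitem[Ya]{Ya} C. T. Yang, \emph{$p$-adic transformation groups}, Michigan Math. J. \textbf{7} (1960), 201--218.

\end{thebibliography}

\end{document}
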